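\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{identity}[lemma]{Identity}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\bf Autocorrelation of Complex Powers of Random Matrix Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain complete asymptotic expansions for the autocorrelation functions of complex powers of characteristic polynomials. They hold for $U(N)$, $USp(2N)$ and $O(2N)$, and for the circular and Jacobi ensembles with any $\beta>0$. The finite sums known for integer powers become sums over a lattice, whose terms are translates of a single series with an explicit leading coefficient. All integrable exponents and all smooth backgrounds are allowed, and the expansions are uniform as long as the shifts are far apart on the scale of the mean spacing. Consequences include the Forrester--Frankel conjectures for smooth backgrounds, the all-orders form of the Fisher--Hartwig conjecture, and Haldane's expansion of every correlation function of the $\mathrm{Sine}_\beta$ process.
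\end{abstract}

\section{Introduction}

Since the work of Keating and Snaith \cite{KS}, characteristic polynomials of random matrices have been the standard model for values of $L$-functions. Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} evaluated the average of any product of such polynomials over $U(N)$, $USp(2N)$ and $O(2N)$. The answer is a finite sum, with one term for each way of reflecting some of the shifts. Other proofs and formulae for ratios followed \cite{BG,CFZ}, and for general $\beta$ the averages were expressed through Jack polynomials \cite{Mat}. These results all require integer powers.

For other powers one meets the problem of Fisher and Hartwig. At $\beta=2$, Deift, Its and Krasovsky \cite{DIK} found the leading asymptotics for fixed shifts, including the sum over competing terms predicted by Basor and Tracy \cite{BT}. Merging shifts are treated in \cite{CK,Fahs,CGMY}. Kozlowski \cite{Koz} and Ivanov, Abanov and Cheianov \cite{IAC,IA} conjectured that all the competing terms, each with its own power series, together form a complete expansion. To our knowledge this has remained open. For general $\beta$ the leading term was conjectured by Forrester and Frankel \cite{FF}.

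In this paper we expand
\begin{equation}\label{eq:I}
I_N=\E\Big[\prod_{l=1}^N e^{V(\phi_l)}\prod_{j=1}^R\Lambda(z_j)^{a_j}\,\overline{\Lambda(z_j)}^{\,b_j}\Big]
\end{equation}
to all orders. Here $\Lambda$ is the characteristic polynomial, the $\phi_l$ are the eigenangles, $|z_j|=1$, and $V$ is smooth and complex valued. The exponents are complex, subject only to the integrability condition $\re(a_j+b_j)>-1$. The least distance $d$ between the shifts need only satisfy $Nd\to\infty$. The results are Theorem \ref{thm:U} for the circular ensembles and Theorem \ref{thm:J} for the Jacobi ensembles.

The closest earlier work is that of Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN}. For the circular ensembles they prove the leading term for real powers $|\Lambda|^{q_j}$ with $q_j>-1$. Their formula is uniform as $Nd\to\infty$ when the negative $q_j$ have sum greater than $-2$. They also treat real exponentials of $\arg\Lambda$, jumps with small parameters, and real analytic backgrounds. Uniform upper bounds were obtained earlier by Assiotis and Najnudel \cite{AN}. Assiotis \cite{As}, building on Qu and Valk\'o \cite{QV}, found the leading decay of the $\mathrm{Sine}_\beta$ pair correlation, and listed the complete expansion and the higher correlations as open. An unpublished manuscript on large-distance expansions is announced in \cite{CMNN}; we have not seen it.

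Like \cite{AN,CMNN}, we start from the random Szeg\H{o} recursion of Killip and Nenciu \cite{KN}. Correcting such a recursion by oscillatory terms is a device used in \cite{CMNN,As}, and \cite{As} controls high frequencies by translating the noise. Our main additional tool is a differential equation in the shifts which is compatible with the recursion. It is a form of the compatibility, found by Tarasov and Varchenko \cite{TV}, between the Knizhnik--Zamolodchikov equations and dynamical difference equations. It removes all small denominators, identifies the constants and controls negative exponents. The background is added by Johansson's change of variables \cite{Joh}. We do not claim that the series converge, and we do not treat bounded $Nd$ or backgrounds of finite smoothness.

There is one section for each symmetry type. The whole argument is given for the unitary case, and the later sections supply the changes needed for the other two. In each case we compare the answer with the formulae previously known or conjectured.

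\section{Unitary group: $U(N)$ and the circular ensembles}\label{sec:U}

Fix $\beta>0$ and put $\gamma=2/\beta$. Let the $\phi_l$ have joint density proportional to $\prod_{l<l'}|e^{i\phi_l}-e^{i\phi_{l'}}|^\beta$, so that $\beta=2$ is $U(N)$. Set $\Lambda(z)=\prod_l(1-ze^{-i\phi_l})$. Powers are taken factor by factor, with the principal logarithm. The points $z_j=e^{i\theta_j}$ are distinct, and $d$ is their least distance, capped at $1$. For $n\in\mathbb Z^R$ write $|n|=\sum|n_j|$ and $z^n=\prod z_j^{n_j}$. Let $V_m$ be the Fourier coefficients of $V$, and let $V_\pm(z)=\sum_{m\ge1}V_{\pm m}z^{\pm m}$. Define
\[
\rho(a,b)=\gamma\sum_j a_jb_j,\qquad \Pi(a,b)=\prod_{j\ne l}(1-z_j/z_l)^{-\gamma a_jb_l},
\]
\begin{equation}\label{eq:G}
\mathcal G(a_j,b_j)=\lim_{N\to\infty}N^{-\gamma a_jb_j}\prod_{k=0}^{N-1}
\frac{\Gamma(1+k/\gamma)\,\Gamma(1+k/\gamma+a_j+b_j)}{\Gamma(1+k/\gamma+a_j)\,\Gamma(1+k/\gamma+b_j)},
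\end{equation}
\[
\mathcal E(a,b;V)=\Pi(a,b)\,e^{\gamma\sum_{m\ge1}mV_mV_{-m}}\prod_j\mathcal G(a_j,b_j)\,e^{-\gamma a_jV_+(z_j)-\gamma b_jV_-(z_j)} .
\]
Finally put $\tilde a=(a+\bar b)/2$ and $B_N=N^{\rho(\tilde a,\bar{\tilde a})}\Pi(\tilde a,\bar{\tilde a})$. This positive number measures the average of the modulus of the integrand.

\begin{theorem}\label{thm:U}
Let $\beta>0$ and $V\in C^\infty$. There are polynomials $\Psi_0=1,\Psi_1,\Psi_2,\dots$ in $a$ and $b$ with the following property. Put
\[
F_{N,K}(a,b)=N^{\rho(a,b)}\,\mathcal E(a,b;V)\sum_{r=0}^K\frac{\Psi_r(a,b)}{N^r}.
\]
Then for every $A>0$ and all sufficiently large $K$, as $Nd\to\infty$,
\begin{equation}\label{eq:main}
e^{-NV_0}I_N=\sum_{\substack{|n|\le K\\ n_1+\cdots+n_R=0}}z^{Nn}F_{N,K}(a-n,b+n)+O\big((Nd)^{-A}B_N\big).
\end{equation}
This is uniform in the $z_j$, and for $(a,b)$ in compact subsets of $\{\re(a_j+b_j)>-1\}$. Moreover $\Psi_r$ is a polynomial of degree at most $r$ in the $\cot\frac12(\theta_j-\theta_l)$. Its coefficients are smooth in $\theta$ on the whole torus, and independent of $\theta$ when $V=0$.
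\end{theorem}

If $d\ge N^{-1+\epsilon}$, the error can be made smaller than any power of $N$. If $b=\bar a$, then $B_N$ has the size of the leading term, so the relative error is $O((Nd)^{-A})$ throughout. The $\Psi_r$ are computed recursively. For instance, when $V=0$,
\[
\Psi_1=\frac\gamma2\sum_ja_jb_j\big(\gamma(a_j+b_j+1)-1\big)-\gamma\sum_{j\ne l}a_jb_l\big(\gamma(a_l+b_j+1)-1\big)\frac{z_j}{z_l-z_j}.
\]

In the proof we take $V_0=0$ and $A$ an integer. We write $X=kd$, where $k$ is the current index, and assume that $X$ is large. Constants are independent of $k$, $N$ and the $z_j$, and locally uniform in $(a,b)$. ``Degree in the cotangents'' has the meaning given in the theorem.

\subsection{The Szeg\H{o} recursion}

Let $\eta,\alpha_1,\alpha_2,\dots$ be independent, where $\eta$ is uniform on the unit circle and $\alpha_k$ has density proportional to $(1-|\alpha|^2)^{k/\gamma-1}$ on the disc. Define
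\begin{equation}\label{eq:szego}
P_1=1,\quad Q_1=z,\qquad P_{k+1}=P_k-\alpha_kQ_k,\quad Q_{k+1}=z(Q_k-\bar\alpha_kP_k).
\end{equation}
By \cite{KN}, in the form stated in \cite[\S2.1]{Kil}, $\Lambda$ has the law of $P_N-\eta Q_N$. Recall that $P_k$ has no zeros in the closed disc and that $Q_k(z)=z^k\overline{P_k(1/\bar z)}$. The ratio $w_k=Q_k/P_k$ is a Blaschke product, with $|w_k(z)|\le|z|$ in the disc. Put $L_k=\log P_k=\sum_{m<k}\log(1-\alpha_mw_m)$ and
\[
W_k=\exp\sum_j\big(a_jL_k(z_j)+b_j\overline{L_k(z_j)}\big),\qquad M_k(a,b)=\E W_k,\qquad \M_k=\E|W_k|.
\]
Since $|\Lambda|\le2|P_N|\le2^N$ on the circle, $\M_k$ is finite and $M_k$ is holomorphic for $\re(a_j+b_j)>-1$. For $R=1$, Gauss's hypergeometric sum shows that $M_k$ is the product of the factors numbered $1,\dots,k-1$ in (\ref{eq:G}). We call this product $M_k^\circ$.

Define a complex measure on the torus by $\int h\,d\mu_k=\E[W_k\,h(w_k(z_1),\dots,w_k(z_R))]$. Then
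\begin{equation}\label{eq:shift}
\int w^n\,d\mu_k=z^{kn}M_k(a-n,b+n),
\end{equation}
and the shift $(a,b)\mapsto(a-n,b+n)$ does not change $\M_k$. When $V=0$,
\begin{equation}\label{eq:last}
I_N=\E\int f\,d\mu_N,\qquad f=\prod_j(1-\eta w_j)^{a_j}(1-\bar\eta\bar w_j)^{b_j}.
\end{equation}
We have $\mu_{k+1}=T_k^*\mu_k$, where
\[
T_kh(w)=\E\Big[\prod_j(1-\alpha_kw_j)^{a_j}(1-\bar\alpha_k\bar w_j)^{b_j}\;h\Big(z\,\frac{w-\bar\alpha_k}{1-\alpha_kw}\Big)\Big].
\]

Now $\E|\alpha_k|^{2s}=s!/(1+k/\gamma)_s$. The event $|\alpha_k|>\frac12$ makes an exponentially small contribution to every fixed moment of $(1-|\alpha_k|)^{-1}$. So Taylor's theorem gives
\begin{equation}\label{eq:taylor}
T_kw^n=z^nw^n\Big(1+\sum_{s=1}^qk^{-s}t_s(w;a-n,b+n)+O(k^{-q-1})\Big).
\end{equation}
Here $t_s$ is a trigonometric polynomial of degree at most $2s$, independent of $z$ and polynomial in the exponents. The first is $t_1=\gamma(\sum a_jw_j)(\sum b_j\bar w_j)$. In the same way, for any complex measure $\mathbf c$ of bounded mass on the closed disc,
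\begin{equation}\label{eq:step}
\E\Big[\exp\re\int\log(1-\alpha_kw_k)\,d\mathbf c\ \Big|\ \alpha_1,\dots,\alpha_{k-1}\Big]=1+O(1/k).
\end{equation}
Hence $\|T_k^*\|\le1+O(1/k)$ in total variation, and there is a constant $c$ such that
\begin{equation}\label{eq:doubling}
(k'/k)^{-c}\le\M_{k'}/\M_k\le(k'/k)^c\qquad(k'\ge k).
\end{equation}

Call $\sum_mh_m(a,b)w^m$ \emph{divisible} if each $h_m$ is a polynomial multiple of
\[
\pi_m(a,b)=\prod_{m_j>0}a_j(a_j-1)\cdots(a_j-m_j+1)\prod_{m_j<0}b_j(b_j-1)\cdots(b_j+m_j+1).
\]
The $t_s$ are divisible by the binomial theorem. Also $\pi_n(a,b)\pi_m(a-n,b+n)$ is a multiple of $\pi_{n+m}(a,b)$, so each coefficient in the expansion of $T_k$ preserves divisibility.

\subsection{A differential identity}

Let $F(z;P,Q)$ be a locally holomorphic function of finitely many triples $(z_l,P_l,Q_l)$. Put $F^\alpha(z;P,Q)=F(z;P-\alpha Q,z(Q-\bar\alpha P))$ and
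\[
\mathcal H_j^k=z_j\partial_{z_j}+kQ_j\partial_{Q_j}+\gamma\sum_{l\ne j}\frac{z_jP_jQ_l-z_lQ_jP_l}{z_l-z_j}\,\big(\partial_{P_j}\partial_{Q_l}-\partial_{Q_j}\partial_{P_l}\big).
\]

\begin{identity}\label{id:KZ}
With $U=P_j(z_j\partial_{Q_j}F)^\alpha$ and $U'=Q_j(\partial_{P_j}F)^\alpha$,
\[
\mathcal H_j^kF^\alpha-(\mathcal H_j^{k+1}F)^\alpha=\big(k\bar\alpha-\gamma(1-|\alpha|^2)\partial_\alpha\big)U-\big(k\alpha-\gamma(1-|\alpha|^2)\partial_{\bar\alpha}\big)U'.
\]
\end{identity}

To prove this, put $G(z;P,Q)=F(z;P,zQ)$ and
\[
\Delta=P_jQ_l-Q_jP_l,\qquad\omega=\partial_{P_j}\partial_{Q_l}-\partial_{Q_j}\partial_{P_l},\qquad t=z_j/(z_l-z_j).
\]
The $l$th summand of $\mathcal H^k_j$ is $(t\Delta-Q_jP_l)\omega$. Rewritten as an operator on $G$, $\mathcal H_j^{k+1}$ has first-order part $z_j\partial_{z_j}+kQ_j\partial_{Q_j}$ and $l$th summand $\Delta(t\omega-\partial_{Q_j}\partial_{P_l})$. The substitution $(P,Q)\mapsto(P-\alpha Q,Q-\bar\alpha P)$ multiplies $\Delta$ by $1-|\alpha|^2$, and passing $\omega$ through it produces the same factor. So the terms containing $t$ cancel. With the derivatives of $G$ evaluated at the substituted point, what remains is
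\[
k(\bar\alpha P_jG_{Q_j}-\alpha Q_jG_{P_j})+\gamma(1-|\alpha|^2)\sum_l\big(P_jQ_lG_{Q_jP_l}-Q_jP_lG_{P_jQ_l}\big).
\]
We have included the term $l=j$, which is zero. Since $\partial_\alpha=-\sum Q_l\partial_{P_l}$ and $\partial_{\bar\alpha}=-\sum P_l\partial_{Q_l}$, this proves the identity.

Integration by parts shows that the right side has mean zero for $\alpha=\alpha_k$. Also, the second-order part of $\mathcal H_j^1$ vanishes at $(P,Q)=(1,z)$. Applying the identity at each step of (\ref{eq:szego}) and adding, we obtain
\begin{equation}\label{eq:KZ}
z_j\partial_{z_j}\E F(z;P_k(z),Q_k(z))=\E(\mathcal H_j^kF)(z;P_k(z),Q_k(z)).
\end{equation}
For $F=\prod P_l^{a_l}Q_l^{b_l}$ and $w=Q/P$, the $l$th summand of $\mathcal H^k_j$ multiplies $F$ by
\begin{equation}\label{eq:mono}
\frac{z_j-z_lw_j/w_l}{z_l-z_j}\,\big(a_jb_l-b_ja_lw_l/w_j\big).
\end{equation}

We use (\ref{eq:KZ}) only when the differentiated point $x$ is inside the disc and every point on the circle has $\re(a_l+b_l)\ge1$. Then $U$, $U'$ and their $\alpha$-derivatives are bounded, so there are no boundary terms. In particular, let $\langle\cdot\rangle$ be the normalized average with the positive weight $\exp\re\int L_k\,d\mathbf c$. Here $\mathbf c$ has compact support in the open disc, apart from atoms on the circle of the kind just allowed. Insert a factor $\log P_k(x)$ in $F$ and use $\overline{P_k(y)}=\bar y^kQ_k(1/\bar y)$. This gives, first for atomic $\mathbf c$ and then by approximation,
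\begin{equation}\label{eq:loop}
\langle xL_k'(x)\rangle=\frac\gamma2\int\Big\langle\frac{x\bar y-w_k(x)\overline{w_k(y)}}{1-x\bar y}\Big\rangle\,d\bar{\mathbf c}(y).
\end{equation}

\subsection{Individual frequencies}

\begin{lemma}\label{lem:formal}
There is a formal series $h_k=1+\sum_{r\ge1}k^{-r}h^{(r)}(w)$ with
\[
T_kh_{k+1}=(1+1/k)^\rho h_k.
\]
Each $h^{(r)}$ is a divisible trigonometric polynomial of degree at most $2r$. Its coefficients are polynomials in $a$, $b$ and the cotangents, of degree at most $r$ in the latter.
\end{lemma}

Write $T_k=T_k^0Z$, where $Zh(w)=h(zw)$ and $T^0_k$ is independent of $z$. The equation becomes
\[
Zh_{k+1}=(1+1/k)^\rho(T_k^0)^{-1}h_k.
\]
For $m\ne0$, its $w^m$ coefficient at order $r$ gives $(z^m-1)h_m^{(r)}$ in terms of lower orders. Its constant term at order $r+1$ gives $rh_0^{(r)}$ in terms of lower orders and the other $h^{(r)}_m$, by a formula not involving $z$. For $r=0$ this last equation holds automatically, because $t_1$ has constant term $\rho$. So there is a divisible solution of the right degree, with coefficients rational in $z$. Every solution in nonnegative powers of $1/k$ is a multiple of it.

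It remains to remove the denominators $z^m-1$. On functions $h(w)\prod P_l^{a_l}Q_l^{b_l}z_l^{-kb_l}$, the operator $\mathcal H_j^k$ acts on $h$ as
\[
H^k=z_j\partial_{z_j}+kw_j\partial_{w_j}+\Omega.
\]
By (\ref{eq:mono}), $\Omega$ has coefficients of degree one in the cotangents. Expanding Identity \ref{id:KZ} in powers of $\alpha$ and $\bar\alpha$ and averaging gives $H^kT_k=T_kH^{k+1}$ as formal series. So $H^kh_k$ is another solution. It therefore equals $\lambda h_k$, where $\lambda$ is the constant term of $\Omega1$. In other words,
\[
m_j\,h^{(r+1)}_m=\big[(\lambda-z_j\partial_{z_j}-\Omega)h^{(r)}\big]_m .
\]
For $m\neq0$ choose $j$ with $m_j\ne0$, and for $m=0$ use the formula not involving $z$. The lemma follows by induction on $r$.

\begin{lemma}\label{lem:modes}
There is a holomorphic function $\mathcal C(a,b)$ such that, for every $A$,
\[
M_k(a,b)=\sum_{r<A}\sum_{|m|\le2r}\frac{g_m^{(r)}(a,b)}{k^r}\,z^{km}\,(k^\rho\mathcal C)(a-m,b+m)+O(X^{-A}\M_k).
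\]
Here $g^{(0)}=1$, and $g^{(r)}$ has the properties listed for $h^{(r)}$. For each fixed $n$,
\begin{equation}\label{eq:size}
(k^\rho\mathcal C)(a-n,b+n)=O\big(\min(1,X^{c+\re\rho(a-n,b+n)})\,\M_k\big).
\end{equation}
\end{lemma}

Truncate $h_k$ after order $q$. The defect in its recursion consists of terms $O(d^{-r}k^{-r-s})$ with $r\le q$, $s\ge1$ and $r+s>q$. It is therefore $O(k^{-1}X^{-q})$. So the increments of $k^{-\rho}\int h_k\,d\mu_k$ are $O(k^{-1-\re\rho}X^{-q}\M_k)$. For large $q$ they are summable by (\ref{eq:doubling}), and
\[
\int h_k\,d\mu_k=k^\rho\mathcal C+O(X^{-q}\M_k).
\]
The limit $\mathcal C$ is holomorphic and independent of $q$. In particular $k^\rho\mathcal C=O(\M_k)$. Using this bound at an index of order $1/d$, and then (\ref{eq:doubling}), gives (\ref{eq:size}).

By (\ref{eq:shift}), the integral on the left is a difference operator in $(a,b)$, of the form $1+O(1/X)$, applied to $M_k$. All shifts of $(a,b)$ share the same $\M_k$, so we may invert this operator by a finite Neumann series. Composition preserves the degree bounds and divisibility. This proves the lemma.

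Note that $\re\rho(a-n,b+n)=-\gamma\sum n_j^2+O(|n|)$. Thus only finitely many terms matter at any given order.

\subsection{The constant}

Put $\chi(a,b)=\prod_j\Gamma(1+a_j+b_j)/\big(\Gamma(1+a_j)\Gamma(1+b_j)\big)$.

\begin{lemma}\label{lem:const}
We have $\chi(a,b)\,\mathcal C(a,b)=\mathcal E(a,b;0)$, and $\M_k\asymp B_k$.
\end{lemma}

Fix the $z_j$, and suppose first that $b=\bar a$ and $|a_j-\frac34|<\frac18$ for all $j$. Let $\langle\cdot\rangle$ have the weight $W_k$, and let $\langle\cdot\rangle^\circ$ have the weight of the point $z_1$ alone. We compare the two averages along the radius $x=rz_1$, with $r=e^{-t}$. Put $u=w_k(x)/w_k(z_1)$ and $y_p=\langle u^p\rangle$. Apply (\ref{eq:KZ}) with exponents $(-p,p)$ at $x$ and $(a_1+p,b_1-p)$ at $z_1$. By (\ref{eq:mono}), for $p\ge1$,
\begin{equation}\label{eq:ode}
\frac{dy_p}{dt}=-kpy_p+\frac{\gamma p}{1-r}\Big[(p-b_1)(y_{p+1}-ry_p)+(p+a_1)(ry_{p-1}-y_p)\Big]+O(p^2).
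\end{equation}
The other points contribute only to the error term. So $\delta_p=y_p-\langle u^p\rangle^\circ$ satisfies the same system, with $\delta_0=0$, $|\delta_p|\le2$, and $\delta_p=0$ at $t=0$.

The quantity
\[
(p+1)|p-b_1|+r(p-1)|p+a_1|-p\re\big(r(p-b_1)+p+a_1\big)
\]
is affine in $r$. At both $r=0$ and $r=1$ it is at most $-\re a_1+9(\im a_1)^2$, which is negative. Let $Y=\max_p|\delta_p|/p$. Where $Y>0$, the maximum is attained at some $p\le2/Y$, and (\ref{eq:ode}) gives $Y'\le p(C-kY)$ almost everywhere. Hence $Y\le C/k$ and $Y\le2\sqrt{Ct}$. Since also $|\delta_1|\le2r$,
\[
\int_0^1\frac{|\delta_1|}{r(1-r)}\,dr\to0\qquad(k\to\infty).
\]

For $l\ne1$, the bounded analytic function $y(x)=\langle w_k(x)/w_k(z_l)\rangle$ satisfies $xy'=ky+O(1)$ on compact subsets of the disc, again by (\ref{eq:KZ}). By Cauchy's estimate it tends to zero. Now integrate (\ref{eq:loop}) along the radius for both averages, and subtract. Dominated convergence gives
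\[
\partial_{a_1}\log\frac{M_k}{M^\circ_k(a_1,b_1)}=\langle L_k(z_1)\rangle-\langle L_k(z_1)\rangle^\circ\longrightarrow-\gamma\sum_{l\ne1}b_l\log(1-z_1/z_l)=\partial_{a_1}\log\Pi .
\]
The convergence is bounded in the parameters, and the same holds for every $a_j$ and $b_j$.

Whenever $b=\bar a$, Lemma \ref{lem:modes} with $A=1$ says that $M_k=k^\rho\mathcal C\,(1+O(1/X))$. It follows that $\mathcal C$ is a constant multiple of $\Pi\prod_j\lim k^{-\gamma a_jb_j}M_k^\circ(a_j,b_j)$ on our set of parameters. That set is a set of uniqueness for holomorphic functions, and both sides equal $1$ at $a=b=0$. This proves the first assertion. The second follows because $\M_k=M_k(\tilde a,\bar{\tilde a})$.

\subsection{High frequencies}

\begin{lemma}\label{lem:tail}
Let $\mu_k^K$ be the part of the Fourier series of $\mu_k$ with $|n|\le K$. For every $A$ and all large $K$, the measure $\xi_k=\mu_k-\mu_k^K$ has total variation $O(X^{-A}\M_k)$.
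\end{lemma}

By Lemma \ref{lem:modes} there is a $K_0$ such that each fixed Fourier coefficient with $|n|>K_0$ is $O(X^{-A}\M_k)$. The difficulty is to sum them. Take $K>K_0+2A$. We first note that
\begin{equation}\label{eq:xi}
\xi_{k+1}=T_k^*\xi_k+O(k^{-1}X^{-A}\M_k).
\end{equation}
Indeed, the difference is the part of $T_k^*\mu_k^K$ with $|n|>K$, minus the part of $T_k^*\xi_k$ with $|n|\le K$. By (\ref{eq:taylor}), up to an error $O(k^{-A-1})$, the operator $T_k$ moves a frequency by at most $2A$, and does so with a coefficient $O(1/k)$. The same is true of $T_k^*$, as one sees by changing variables and expanding in $\alpha_k$. So only frequencies within $2A$ of the cutoff contribute, and (\ref{eq:xi}) follows.

Next let $\ell=\epsilon k+O(1)$, and let $\mathcal T$ be the evolution from time $k$ to time $k+\ell$. We claim that for each small $\epsilon$ there is a trigonometric polynomial $\mathcal K$, independent of $k$ and $z$, such that for large $X$ and every measure $\nu$,
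\begin{equation}\label{eq:smooth}
\|\mathcal T\nu-\mathcal K*\mathcal T\nu\|\le\tfrac12\|\nu\| .
\end{equation}
It suffices to take $\nu$ to be a unit mass at a point $w$. For $k\le m<k+\ell$ put $u_{m,j}=w_jz_j^{m-k}$. At each $z_j$, the vector $(P_m,z_j^{k-m}Q_m)$ is obtained from $(P_k,Q_k)$ by a matrix $\mathsf A_m$, where
\[
\mathsf A_k=1,\qquad\mathsf A_{m+1}=\begin{pmatrix}1&-\alpha_mz_j^{m-k}\\-\bar\alpha_mz_j^{k-m}&1\end{pmatrix}\mathsf A_m .
\]
By Doob's inequality, all the $\mathsf A_m$ are within $\epsilon^{1/4}$ of the identity, outside an event of probability $O(\epsilon^{1/2})$. Together with (\ref{eq:step}), this gives $\E|W_{k+\ell}/W_k-1|=O(\epsilon^{1/4})$. So we may replace $\mathcal T\nu$ by the unweighted law $\pi$ of the phases $\psi_j=\arg w_{k+\ell}(z_j)$.

Let $t\in\mathbb R^R$ be uniform in the ball of radius $\delta\sqrt\epsilon$, independently of the $\alpha_m$. Replace $\alpha_m$ by
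\begin{equation}\label{eq:perturb}
\alpha_m+\frac{i}{2\ell}\sum_lt_l\,\bar u_{m,l}.
\end{equation}
The density of $\alpha_m$ has Fisher information $O(k)$ under translations. So the squared Hellinger distance between the old and new joint laws is $O(\ell\cdot k|t|^2/\ell^2)=O(\delta^2)$, and $\pi$ changes by $O(\delta)$.

Each matrix factor changes by $O(|t|/\ell)$. Hence on the good event all the partial products remain $1+O(\epsilon^{1/4})$, for every $t$ in the ball. Differentiating the product gives
\[
\frac{\partial\psi_j}{\partial t_l}=\frac1\ell\sum_m\re(u_{m,j}\bar u_{m,l})+O(\epsilon^{1/4})=\delta_{jl}+O\Big(\epsilon^{1/4}+\frac1{\ell d}\Big).
\]
Thus $t\mapsto\psi(t)$ is injective, and carries the uniform law on the ball to within $O(\epsilon^{1/4}+1/(\ell d))$ of its translate by $\psi(0)$. So $\pi$ is within $O(\delta+\epsilon^{1/4}+1/(\ell d))$ of its convolution with that uniform law. Choose $\delta$ small, and approximate the uniform density in $L^1$ by $\mathcal K$. This proves (\ref{eq:smooth}).

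By (\ref{eq:xi}), $\xi_{k+\ell}=\mathcal T\xi_k+O(X^{-A}\M_k)$. Also $\mathcal K*\xi_{k+\ell}=O(X^{-A}\M_k)$, because it involves finitely many frequencies, all beyond $K$. Hence
\[
\|\xi_{k+\ell}\|\le\tfrac12\|\xi_k\|+O(X^{-A}\M_k).
\]
Choose $\epsilon$ with $(1+2\epsilon)^{A+c}<\frac32$. Then $e_k=X^A\|\xi_k\|/\M_k$ satisfies $e_{k+\ell}\le\frac34e_k+O(1)$. It is bounded while $X$ is bounded, so it is always bounded. This proves the lemma.

\subsection{The last coefficient}

The function $f$ in (\ref{eq:last}) may be unbounded, so we need one further estimate. Write $S(g)=\sum_lg(\phi_l)-Ng_0$, where $g_0$ is the mean of $g$.

\begin{lemma}\label{lem:UI}
There is a $p>1$ such that, uniformly for real $g$ in bounded subsets of $C^2$,
\[
\E\big[|W_Nf|\,(1+|f|^{p-1})\,e^{S(g)}\big]=O(\M_N).
\]
\end{lemma}

Put $r=1-1/N$, $r'=1-2/N$ and $\tau=\prod_j(1-|w_N(rz_j)|)^{-1}(1-|w_N(r'z_j)|)^{-1}$. Let
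\[
\Theta=\exp\Big(S(g)+\re\sum_j\big(c_j\log\Lambda(rz_j)+c_j'\log\Lambda(r'z_j)\big)\Big),
\]
where $c_j$ and $c_j'$ are bounded and $c_j+c_j'=2\tilde a_j$. We first show that, for every fixed $B$,
\begin{equation}\label{eq:reg}
\E[\Theta\tau^B]=O(\M_N).
\end{equation}

Replacing $g$ by its Poisson integral at radius $r$ shows that
\[
S(g)=\re\int\log\Lambda(re^{i\theta})\,\mathbf a(\theta)\,d\theta+O(1),
\]
where $\mathbf a$ has absolutely summable Fourier coefficients. The factor $1-\eta w_N$ of $\Lambda$ contributes $O(1)$ to this integral, by Littlewood's subordination theorem. It contributes at most a power of $\tau$ to the rest of $\Theta$.

Condition on time $k=\lceil N/2\rceil$. By (\ref{eq:step}), the factor coming from steps $k,\dots,N-1$ has bounded moments of all orders. So does $\tau$. Indeed, with $J_m=(1-|\alpha_m|^2)/|1-\alpha_mw_m(x)|^2$, the recursion gives
\[
1-|w_N(x)|^2\ge(1-|x|^2)\sum_{m=k}^{N}\prod_{i=m}^{N-1}|x|^2J_i .
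\]
Each $J_i^{-B}$ has conditional mean $1+O(1/i)$, so Jensen's inequality applies.

We are left with $\Theta$ in which $\log\Lambda$ is replaced by $L_k$, and we deform it in three steps. Throughout, (\ref{eq:loop}) gives $\langle xL_k'(x)\rangle=O(1/(1-|x|))$.
\begin{itemize}
\item The Taylor coefficients of $\langle L_k\rangle$ are bounded. So scaling $\mathbf a$ down to zero changes the mean by a bounded factor.
\item Moving $r'$ to $r$ also changes the mean by a bounded factor.
\item Finally move $r$ to $1$. The diagonal terms supplied by (\ref{eq:loop}) are nonnegative, because $|w_k(x)|\le|x|$. So the logarithmic derivative of the mean is at least $-C/d$.
\end{itemize}
The mean at $r=1$ is $\M_k\asymp\M_N$, and (\ref{eq:reg}) follows.

Now take $c_j=4\tilde a_j$ and $c_j'=-2\tilde a_j$, and put $\varrho=\prod_j|\Lambda(rz_j)/\Lambda(z_j)|$. Since $|P_N(rz_j)|\ge r^{N/2}|P_N(z_j)|$, we have $1+|f|\le C\varrho\tau$. By H\"older's inequality for the weight $\Theta$, together with (\ref{eq:reg}), it suffices to find $p,s>1$ such that
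\[
\E\Big[\Theta\prod_lu(\phi_l)\Big]=O(\M_N),\qquad\text{where}\quad\prod_lu(\phi_l)=\big(|W_Nf|\,e^{S(g)}\varrho^{p-1}/\Theta\big)^s .
\]
Write $t_j=|e^{i\phi}-z_j|$. The ratio $|W_Nf|e^{S(g)}/\Theta$ involves only second differences in the radius. So $u\le1+C\sum_j(1+Nt_j)^{-2}$ if all $t_j\ge1/N$. If $t_j\le1/N$ and $p$, $s$ are close to $1$, then $u\le C(Nt_j)^{-q}$ for some $q<1$.

Let $\omega(\phi)$ be the one-particle factor of $\Theta$. It changes by at most a factor $C(1+Nt)^C$ over a distance $t$. Let $T$ be any trigonometric polynomial of degree at most $N$, and let $\mathcal D$ be the Fej\'er kernel of order $N$, centred at $\theta_j$ and scaled to equal $1$ there. By Bernstein's inequality, $|T\mathcal D^M|$ exceeds half its maximum on some arc $J$ of length $\gg_M1/N$. For large fixed $M$ this gives
\[
\int_{t_j\le1/N}|T|^\beta\omega u\le\frac CN\,\omega(\theta_j)\inf_J|T\mathcal D^M|^\beta\le C\int_J|T|^\beta\omega\,(1+Nt_j)^{-2}.
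\]
Consequently $\int|T|^\beta\omega u\le\int|T|^\beta\omega u^*$, where, for suitable constants $B$ and $C$,
\[
u^*(\phi)=e^{C/N}\prod_j\Big|\frac{1-r'z_je^{-i\phi}}{1-rz_je^{-i\phi}}\Big|^B .
\]
As a function of one eigenangle, the joint density has the form $|T|^\beta$. So we may replace $u$ by $u^*$ for one particle after another. The resulting average is covered by (\ref{eq:reg}), and the lemma is proved.

We can now prove Theorem \ref{thm:U} for $V=0$. H\"older's inequality and Lemmas \ref{lem:tail} and \ref{lem:UI} give
\[
\E\int f\,d\xi_N=O(X^{-A(1-1/p)}\M_N),
\]
where $A$ is arbitrary. The coefficient of $w^n$ in $f$ is $(-\eta)^{\sum n_j}\chi(a-n,b+n)$. Averaging over $\eta$ therefore gives, for large $K$,
\[
I_N=\sum_{|n|\le K,\ \sum n_j=0}z^{Nn}\,(\chi M_N)(a-n,b+n)+O(X^{-A}\M_N).
\]
Insert Lemmas \ref{lem:modes} and \ref{lem:const}, and collect terms with the same total shift. Those near the cutoff are negligible by (\ref{eq:size}). We obtain (\ref{eq:main}) with
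\[
\Psi_r(a,b)=\sum_m\frac{\chi(a+m,b-m)}{\chi(a,b)}\,g_m^{(r)}(a+m,b-m).
\]
The ratio of the $\chi$'s is a rational function with denominator $\pi_m(a+m,b-m)$. So $\Psi_r$ is a polynomial, by divisibility.

\subsection{The background}\label{sec:back}

Suppose first that $V$ is real. For $0\le s\le1$, let $[G]$ denote the average (\ref{eq:I}) with $V$ replaced by $sV$ and a factor $G$ inserted. We take $G=\prod_iS(g_i)$ with smooth $g_i$. All our estimates are multilinear in the $g_i$ and involve finitely many derivatives. By Fourier expansion they extend to multilinear statistics with any smooth kernel. Lemma \ref{lem:UI} gives $[G]=O(\M_N)$.

Move all the $\phi_l$ and $\theta_j$ along the flow of a smooth vector field $v$. This multiplies the integrand and the volume element by smooth factors. Differentiating, with $D_v=\sum_jv(\theta_j)\partial_{\theta_j}$, we find
\[
D_v[G]=\Big[\sum_lv(\phi_l)\partial_{\phi_l}G+G\,\Xi\Big],
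\]
\[
\Xi=-\frac N\gamma S(\tilde v)+Ny_0+\frac1\gamma(S\otimes S)(k_v)+S\big(y+(1-\tfrac1\gamma)v'\big).
\]
Here $\tilde v$ is the conjugate function, $k_v(\phi,\phi')=\frac12(v(\phi)-v(\phi'))\cot\frac12(\phi-\phi')$, and $y_0$ is the mean of
\[
y=svV'+\tfrac12\sum_j\big(v-v(\theta_j)\big)\big((a_j+b_j)\cot\tfrac12(\phi-\theta_j)+i(b_j-a_j)\big).
\]
It follows that all iterated derivatives of $[G]$ by operators $N^{-1}D_v$ are $O(\M_N)$. It also follows that
\begin{equation}\label{eq:ward}
[G\,S(\tilde v)]=\gamma\big(y_0-N^{-1}D_v\big)[G]+\gamma\sum_i(vg_i')_0\,[G/S(g_i)]+N^{-1}[G'].
\end{equation}
The statistic $G'$ has kernels that are smooth in all variables, including $\theta$. It is unchanged by the shifts $(a-n,b+n)$ with $\sum n_j=0$. Taking $G=1$ and $v=-\tilde V$ gives
\begin{equation}\label{eq:transport}
\big(\partial_s+\gamma N^{-1}D_v-\gamma y_0\big)[1]=N^{-1}[G'].
\end{equation}
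For this $v$, a computation with Fourier coefficients shows that $\gamma y_0=\partial_s\log\mathcal E(a,b;sV)$.

We solve these equations formally, in series of the shape (\ref{eq:main}) with amplitude $\mathcal E(a,b;sV)$ and coefficients $\Psi_r[G]$. Passing $y_0-N^{-1}D_v$ through $z^{Nn}$ replaces $(a,b)$ by $(a-n,b+n)$ in $y_0$. So the equations for the $\Psi_r[G]$ do not depend on $n$. Since $(v(\theta_j)-v(\theta_l))\cot\frac12(\theta_j-\theta_l)$ is smooth, $D_v\log\mathcal E$ is smooth, and $D_v$ does not raise the degree in the cotangents.

Equation (\ref{eq:transport}) now gives $\partial_s\Psi_r[1]$ in terms of order $r-1$, and the value at $s=0$ is already known. Then (\ref{eq:ward}) gives $\Psi_r[G]$ by induction on the degree of $G$. The results are polynomials in $a$, $b$ and $s$ of the required kind, and $\Psi_0[1]=1$.

Call a remainder \emph{of order $A$} if it, and all its iterated derivatives by operators $N^{-1}D_v$, are $O(X^{-A}\M_N)$. The flows of these operators change $d$ and $B_N$ by bounded factors in bounded time. At $s=0$, the remainders in the expansion of $[1]$ are arbitrarily small, and their derivatives are $O(\M_N)$. Repeated use of the interpolation inequality $\|h'\|^2\le C\|h\|(\|h\|+\|h''\|)$ along the flows shows that they have arbitrarily high order.

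For general $s$, every $[G]$ has a remainder of order $0$. Suppose that every $[G]$, after subtraction of enough terms, has a remainder of order $A$. Then the remainder of $[1]$ satisfies (\ref{eq:transport}) with a right side of order $A+1$. Since $v$ is real, we may integrate along characteristics, so this remainder has order $A+1$. By (\ref{eq:ward}) and induction on the degree, the same is true for every $G$. This proves (\ref{eq:main}) for real $V$.

For complex $V$, consider the background $\re V+\zeta\im V$. By construction the $\Psi_r$ are polynomials in $\zeta$, so the remainder in (\ref{eq:main}) is entire in $\zeta$. It is $O(\M_N)$ for $|\zeta|\le2$, by Lemma \ref{lem:UI} and (\ref{eq:size}), and it is $O(X^{-A}\M_N)$ on $[-1,1]$. By the two-constants theorem it is $O(X^{-\kappa A}\M_N)$ at $\zeta=i$, with an absolute constant $\kappa>0$. As $A$ is arbitrary, Theorem \ref{thm:U} is proved.

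\subsection{Comparison with earlier formulae and conjectures}

For $\beta=2$ we have $\mathcal G(a,b)=G(1+a)G(1+b)/G(1+a+b)$, where $G$ is the Barnes function. Suppose that $V=0$ and that each $(a_j,b_j)$ is $(1,0)$ or $(0,1)$. The only surviving shifts exchange equally many points of the two kinds, and their leading terms form the combinatorial sum of \cite{CFKRS}. For general exponents, $I_N$ is a Toeplitz determinant, and (\ref{eq:main}) is the all-orders expansion, periodic in the jump exponents, proposed in \cite{Koz,IAC,IA}.

For any $\beta$, the term $n=0$ has strictly the largest power of $N$ exactly when
\[
|\re(a_j-b_j-a_l+b_l)|<2\qquad\text{for all }j,l.
\]
Its leading part is the formula in Conjectures 1 and 2 of \cite{FF}, whose parameters $q_j$ and $b_j$ are our $(a_j+b_j)/\beta$ and $(b_j-a_j)/\beta$. So for smooth backgrounds the first conjecture holds, and the second holds in this range whenever its constant is nonzero. Outside this range, (\ref{eq:main}) gives the Basor--Tracy sum for general $\beta$.

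The uniformity in $d$ also allows us to pass to the bulk limit.

\begin{corollary}
Let $\varrho_R$ be the $R$-point correlation function of $\mathrm{Sine}_\beta$ at unit density, and let $D=\min_{j\ne l}|x_j-x_l|$. For every $A$ and all large $K$, as $D\to\infty$,
\[
\varrho_R(x)=\sum_{\substack{|n|\le K\\ \sum n_j=0}}\prod_j\kappa_{n_j}e^{2\pi in_jx_j}\prod_{j<l}|2\pi(x_j-x_l)|^{4n_jn_l/\beta}\Big(1+\sum_{r=1}^K\psi_{n,r}\Big)+O(D^{-A}).
\]
Here $\psi_{n,r}$ is a homogeneous polynomial of degree $r$ in the $1/(x_j-x_l)$, and
\[
\kappa_n=\prod_{m=1}^{|n|}\frac{\Gamma(1+2m/\beta)}{\Gamma(1-2(m-1)/\beta)} .
\]
\end{corollary}

To see this, take $a_j=b_j=\beta/2$, $V=0$ and $\theta_j=2\pi x_j/N$. The rescaled correlation function of $N+R$ particles is
\[
(1+o(1))\,\big(\mathcal G(\tfrac\beta2,\tfrac\beta2)N^{\beta/2}\big)^{-R}\prod_{j<l}|z_j-z_l|^\beta\,I_N,
\]
and it converges to $\varrho_R(x)$ \cite[Theorem 1.8 and Proposition 2.15]{AN}. Let $N\to\infty$ in (\ref{eq:main}). Only the part of $\Psi_r$ of degree $r$ in the cotangents survives. The phases in $\Pi$ multiply to $(-1)^{(R-1)\sum n_j}=1$. Finally, (\ref{eq:G}) gives $\mathcal G(\frac\beta2-n,\frac\beta2+n)/\mathcal G(\frac\beta2,\frac\beta2)=\kappa_n$.

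This is the expansion predicted by Haldane \cite{Hal} and Forrester \cite{For}, with the amplitudes obtained from a replica calculation by Gangardt and Kamenev \cite{GK}. For $R=2$ the first oscillating term is $2\Gamma(1+2/\beta)^2(2\pi x)^{-4/\beta}\cos2\pi x$, in agreement with \cite{As}.

\section{Unitary symplectic group: $USp(2N)$ and the Jacobi ensembles}

Now let $\phi_1,\dots,\phi_N\in(0,\pi)$ have density proportional to
\[
\prod_{l<l'}|\cos\phi_l-\cos\phi_{l'}|^\beta\prod_l(1-\cos\phi_l)^{\lambda_+}(1+\cos\phi_l)^{\lambda_-},\qquad\lambda_\pm>-\tfrac12 .
\]
Put $\Lambda(z)=\prod_l(1-ze^{i\phi_l})(1-ze^{-i\phi_l})$. The group $USp(2N)$ is the case $\beta=2$, $\lambda_\pm=1$. We take $V$ even and $0<\theta_j<\pi$. Let $d$ be the least distance between the points $z_j$, $\bar z_j$, $1$ and $-1$, capped at $1$. Define
\begin{align*}
\Pi^J&=\Pi\prod_{j,l}(1-z_jz_l)^{-\gamma a_ja_l/2}(1-\bar z_j\bar z_l)^{-\gamma b_jb_l/2}\prod_{j,\pm}(1\mp z_j)^{a_j(\frac12-\gamma\lambda_\pm)}(1\mp\bar z_j)^{b_j(\frac12-\gamma\lambda_\pm)},\\
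\mathcal E^J&=\Pi^J\,e^{\frac\gamma2\sum_{m\ge1}mV_m^2+\sum_\pm(\frac12-\gamma\lambda_\pm)V_+(\pm1)}\prod_j\mathcal G(a_j,b_j)\,e^{-\gamma a_jV_+(z_j)-\gamma b_jV_-(z_j)} .
\end{align*}
Let $F^J$ and $B^J$ be formed from these as $F$ and $B$ were from $\mathcal E$ and $\Pi$.

\begin{theorem}\label{thm:J}
There are polynomials $\Psi^J_0=1,\Psi_1^J,\dots$ in $a$ and $b$ such that, for every $A>0$ and all large $K$, as $Nd\to\infty$,
\[
e^{-NV_0}I_N=\sum_{n\in\mathbb Z^R,\ |n|\le K}z^{2Nn}F^J_{2N,K}(a-n,b+n)+O\big((Nd)^{-A}B^J_{2N}\big).
\]
The range of exponents, the uniformity and the form of the $\Psi^J_r$ are as in Theorem \ref{thm:U}. The cotangents are now those of half the angles between the points $z_j$, $\bar z_j$, $\pm1$.
\end{theorem}

By \cite{KN} and \cite[\S2.1]{Kil}, $\Lambda$ has the law of $P_{2N}+Q_{2N}$, where the $\alpha_k\in(-1,1)$ are independent with densities proportional to
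\[
(1-\alpha^2)^{k\beta/4-1}(1-\alpha)^{p_+}(1-(-1)^k\alpha)^{p_-},\qquad p_\pm=\lambda_\pm+\tfrac12-\tfrac\beta4 .
\]
This is the symmetric law with densities $(1-\alpha^2)^{k\beta/4-1}$, weighted by $P_k(1)^{p_+}P_k(-1)^{p_-}$. We go through the steps of Section \ref{sec:U} in order.

\medskip\noindent\emph{The recursion.} We have $\E\alpha_k=O(1/k)$, $\E\alpha_k^2=\gamma/k+O(k^{-2})$ and $\E\alpha_k^s=O(k^{-\lceil s/2\rceil})$. For each value of $\sigma=(-1)^k$, these moments are rational in $k$. So (\ref{eq:taylor})--(\ref{eq:doubling}) hold, with $t_s$ depending on $\sigma$. The constant term of $t_1$ is still $\rho$.

\medskip\noindent\emph{The identity.} Add to $\mathcal H_j^k$ the operator
\[
\gamma\sum_l\frac{z_jz_lP_jP_l-Q_jQ_l}{1-z_jz_l}\,\big(\partial_{P_j}\partial_{P_l}-\partial_{Q_j}\partial_{Q_l}\big),
\]
with $l=j$ included. It vanishes at $(P,Q)=(1,z)$. Repeat the proof of Identity \ref{id:KZ} with
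\[
\Delta=P_jP_l-Q_jQ_l,\qquad\omega=\partial_{P_j}\partial_{P_l}-\partial_{Q_j}\partial_{Q_l},\qquad t=z_jz_l/(1-z_jz_l).
\]
The summand $(t\Delta-Q_jQ_l)\omega$ becomes $\Delta(t\omega-\partial_{Q_j}\partial_{Q_l})$, and the extra contribution is
\[
\gamma(1-\alpha^2)\sum_l\big(P_jP_lG_{Q_jQ_l}-Q_jQ_lG_{P_jP_l}\big).
\]
The right side of the identity is then $\big(k\alpha-\gamma(1-\alpha^2)\frac d{d\alpha}\big)(U-U')$, which has mean zero for the symmetric law.

To reach the Jacobi law, include $z_l=\pm1$ among the points, with exponents $(p_\pm,0)$. There are no boundary terms, because $1-\alpha^2$ times the Jacobi density vanishes at $\pm1$. At these points $Q_l=\varsigma P_l$ with $\varsigma=z_l^k$, and the two $l$th summands combine to give
\[
\gamma p_\pm\,\frac{z_jP_j-\varsigma z_lQ_j}{z_l-z_j}\,\big(\partial_{P_j}-\varsigma\partial_{Q_j}\big).
\]
Thus (\ref{eq:KZ}) and the relation $H^kT_k=T_kH^{k+1}$ hold for the Jacobi law. The right side of (\ref{eq:loop}) acquires, with $w=w_k$, the extra terms
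\begin{equation}\label{eq:extra}
\gamma\Big\langle\frac12\int\frac{xy-w(x)w(y)}{1-xy}\,d\mathbf c(y)+\sum_\pm p_\pm\frac{\pm x-(\pm1)^kw(x)}{1\mp x}-\frac{x^2-w(x)^2}{1-x^2}\Big\rangle .
\end{equation}

\medskip\noindent\emph{Individual frequencies.} In Lemma \ref{lem:formal}, let $h^{(r)}$ depend also on $\sigma$, and put $Zh(w,\sigma)=h(zw,-\sigma)$. The coefficient of $\sigma w^0$ is found by dividing by $-2$, and its equation does not involve $z$. All coefficients with $m\ne0$ are controlled by $H^k$ as before. Lemma \ref{lem:modes} follows, with $g^{(r)}$ depending on $\sigma$.

\medskip\noindent\emph{The constant.} We keep $\langle\cdot\rangle^\circ$ and $M^\circ_k$ from the \emph{circular} ensemble. Along the radius to $z_1$, the new terms in $\mathcal H$ contribute $O(p^2)$ to (\ref{eq:ode}). So the bounds on $\delta_1$ are unchanged. The averages in (\ref{eq:extra}) which contain $w(x)$ tend to zero, by the same argument as for $w_k(x)/w_k(z_l)$. The remaining terms add
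\[
-\gamma\sum_la_l\log(1-z_1z_l)+\sum_\pm\big(\tfrac\gamma2-\gamma p_\pm\big)\log(1\mp z_1)
\]
to the limit of $\langle L_k(z_1)\rangle-\langle L_k(z_1)\rangle^\circ$. As $\frac\gamma2-\gamma p_\pm=\frac12-\gamma\lambda_\pm$, that limit is $\partial_{a_1}\log\Pi^J$. So Lemma \ref{lem:const} holds with $\mathcal E^J$ and $B^J$.

\medskip\noindent\emph{High frequencies.} In (\ref{eq:perturb}) use the real perturbation $\ell^{-1}\sum_lt_l\im u_{m,l}$. The main term of $\partial\psi_j/\partial t_l$ is then
\[
\frac2\ell\sum_m\im u_{m,j}\,\im u_{m,l}=\delta_{jl}+O(1/(\ell d)).
\]
The matrices $\mathsf A_m$ have a total drift $O(\epsilon)$, which does not affect the estimates. So Lemma \ref{lem:tail} holds.

\medskip\noindent\emph{The last coefficient.} Here $\eta=-1$, the index is $2N$, and $S$ is a centred sum over all $2N$ zeros. In Lemma \ref{lem:UI}, the terms (\ref{eq:extra}) are $O(1/(1-|x|))$ in the first two deformations and $O(1/d)$ in the third. In the comparison of one-particle weights, we include the Jacobi weight in $\omega$ and extend everything evenly to the circle. Averages of $\omega$ over arcs of length $\asymp1/N$ obey the same polynomial bound as before, and this is all that is needed on the arc $J$. As there is no average over $\eta$, every $n\in\mathbb Z^R$ occurs, with coefficient $\chi(a-n,b+n)$. This proves the theorem for $V=0$.

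\medskip\noindent\emph{The background.} In terms of the $2N$ zeros $x=e^{\pm i\phi_l}$, the density has pair exponent $\beta/2$ and one-body weight $\prod_\pm|1\mp x|^{\lambda_\pm-\beta/4}$. The background becomes $V/2$. Use even $g_i$ and odd $v$. Then (\ref{eq:ward}) holds with $2N$ and $2\gamma$ in place of $N$ and $\gamma$, and with $svV'$ in $y$ replaced by
\[
\tfrac s2vV'+\tfrac12v\Big(\big(\lambda_+-\tfrac\beta4\big)\cot\tfrac\phi2-\big(\lambda_--\tfrac\beta4\big)\tan\tfrac\phi2\Big).
\]
Since $S(v)=0$, the statistic $G'$ is invariant under all shifts $n$. Also $\partial_s[1]=\frac12[S(V)]$. So (\ref{eq:transport}) holds with $2N$ in place of $N$, and $\gamma y_0=\partial_s\log\mathcal E^J(a,b;sV)$. The rest of Section \ref{sec:back} applies as it stands, and Theorem \ref{thm:J} is proved.

\subsection{Comparison with the polynomial case}

For $USp(2N)$ take $V=0$, $a_j=1$ and $b_j=0$. Only $n\in\{0,1\}^R$ survive. Writing $\epsilon_j=1-2n_j$, their leading terms are
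\[
\sum_{n\in\{0,1\}^R}z^{2Nn}\prod_{j\le l}\big(1-z_j^{\epsilon_j}z_l^{\epsilon_l}\big)^{-1},
\]
which is the exact formula of \cite{CFKRS}.

\section{Orthogonal group: $O(2N)$}

Here $\beta=2$, and we take $V=0$. We treat the two components in turn.

\subsection{$SO(2N)$}

This is the case $\lambda_\pm=0$ of Theorem \ref{thm:J}. When $a_j=1$ and $b_j=0$, the leading terms are those displayed above, with the product restricted to $j<l$. This again agrees with \cite{CFKRS}.

\subsection{$O^-(2N)$}

The characteristic polynomial is $1-z^2$ times that of $USp(2N-2)$. For $|z|=1$,
\[
(1-z^2)^a(1-\bar z^2)^b=(-z^2)^n(1-z^2)^{a-n}(1-\bar z^2)^{b+n}.
\]
Multiply the symplectic expansion by these factors, and re-expand in powers of $2N$. The result is a complete expansion with the same amplitude $\mathcal E^J$ as for $SO(2N)$, its own polynomials $\Psi_r^J$, and an extra sign $(-1)^{\sum n_j}$. So in the average over $O(2N)$, the leading terms with $\sum n_j$ odd cancel. The cancellation found in \cite{CFKRS} for products of polynomials thus persists, in the leading term of each frequency, for all integrable complex exponents.

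\end{document}
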